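# Conway mutation preserves HOMFLY-PT homology and reduced sl(N) homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the triply graded HOMFLY-PT homology of a knot is invariant under every Conway mutation, as expected by Jaeger in 2011. We also prove this for reduced sl(N) homology for every N ≥ 2. The proof adapts an idea of Kotelskiy, Watson and Zibrowius: a lift to matrix factorizations restricts which summands can occur in the complex of a four-ended tangle.

## 1. Introduction

Let a sphere meet an oriented link $L$ transversely in four points. A *Conway mutation* rotates the tangle inside the sphere by $\pi$ about one of three axes. We orient the mutant to agree with $L$ outside the sphere. One rotation respects the orientations at the four ends and is called *positive*. The other two are *negative*, and require reversing all strands inside the sphere.

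Mutation preserves the HOMFLY-PT polynomial. We ask whether it preserves the Khovanov–Rozansky categorifications [KR1, KR2]: the triply graded homology $\overline H$ and the reduced sl(N) homologies $\overline H_N$. Coefficients are rational, as in the original definitions.

### Previous results

- For Khovanov homology ($N=2$), Wehrli found mutant links with different homology [W1]. Bar-Natan proposed a strategy for knots [BN]. Bloom [Bl] and Wehrli [W2] proved invariance over $\mathbb F_2$.
- Kotelskiy, Watson and Zibrowius proved that reduced Khovanov homology over any field is invariant under component-preserving mutation [KWZ2].
- Mackaay and Vaz computed that the Conway and Kinoshita–Terasaka knots have the same $\overline H$ [MV]. Lobb extended this example to an infinite family of mutant pairs with the same reduced Khovanov–Rozansky homology [Lo].
- The best general result for $N>2$ is due to Jaeger [J, Theorem 1.1 and Corollary 1.2]. He proved that $\overline H_N$ is invariant under component-preserving *positive* mutation when $N$ is *odd*. He deduced invariance of $\overline H$ under positive mutation of knots, and stated the expectation that $\overline H$ is invariant under arbitrary mutation.

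### New results

**Theorem A.** If knots $K$ and $K'$ are related by any Conway mutation, then $\overline H^{i,j,k}(K)\cong\overline H^{i,j,k}(K')$ for all $i,j,k$. The same holds for unreduced HOMFLY-PT homology.

**Theorem B.** Let $N\ge2$, and let the links $L$ and $L'$ be related by any Conway mutation.

1. If the sphere meets only one component, then the sl(N) homologies of $L$ and $L'$, reduced at that component, are isomorphic as bigraded vector spaces. In particular, $\overline H_N$ is a mutation invariant of knots.
2. If the sphere meets two components, the same holds for the homologies reduced at both components.

"Reduced at both components" means the homology of the mapping cone of the second basepoint action on the reduced complex.

Theorem B removes both of Jaeger's restrictions, on the parity of $N$ and on the type of mutation. Part 1 for $N=2$ is contained in [KWZ2]. We make no claim about unreduced sl(N) homology or about integer coefficients.

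### Method

The key idea comes from [KWZ1, KWZ2]. A four-ended tangle gives a complex over a small algebra $\mathcal B$. Its summands correspond to curves on a four-punctured sphere, and mutation can change only their local systems. Matrix factorizations supply an additional obstruction, which excludes the curves on which such a change could occur.

For general $N$, we obtain the same algebra from a two-parameter deformation of the sl(N) potential. The restriction on curves in [KWZ2] uses the mapping class group action on Khovanov's tangle invariant. We replace it with a purely algebraic result, Theorem 2.2, proved in §§3–4. In §§5–6 we apply it to tangles. The use of braid-form tangles and of mapping cones of boundary variables follows Jaeger.

We work over $\mathbb C$, which does not affect dimensions.

## 2. The algebra and the rigidity theorem

A matrix factorization of $W\in R$ is a free $\mathbb Z/2$-graded $R$-module with an odd endomorphism $\delta$ satisfying $\delta^2=W$. Infinite rank is allowed. For a map $f$ between factorizations, put $\partial f=\delta f-(-1)^{|f|}f\delta$. The morphisms of the category $\mathrm{hmf}(R,W)$ are the closed even maps modulo the exact ones. We write $\mathrm{Kos}(r_1,\dots,r_j)$ for a Koszul complex. Tensoring a complex with it means taking iterated cones in the homological direction.

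Define factorizations $F_\circ,F_\bullet$ of $xyz$ over $\mathbb C[x,y,z]$, with bases $\alpha_v,\beta_v$, by

$$\delta\alpha_\circ=x\beta_\circ,\quad \delta\beta_\circ=yz\,\alpha_\circ,\qquad \delta\alpha_\bullet=y\beta_\bullet,\quad \delta\beta_\bullet=xz\,\alpha_\bullet .$$

The even basis elements are $\beta_\circ$ and $\alpha_\bullet$. Write $\bar v$ for the index other than $v$. On $F=F_\circ\oplus F_\bullet$, let $D$ be multiplication by $y$ on $F_\circ$ and by $x$ on $F_\bullet$. Define

$$S\alpha_v=\beta_{\bar v},\quad S\beta_v=z\alpha_{\bar v},\qquad \theta\beta_v=\alpha_v,\qquad \kappa\beta_v=\alpha_{\bar v},\qquad \theta\alpha_v=\kappa\alpha_v=0.$$

The map $\theta$ is odd and the others are even. Evaluation on the basis gives

$$\begin{gathered}
\partial S=\partial D=0,\qquad S^2=z,\qquad \theta^2=0,\\
\partial(\theta S)=SD,\qquad \partial(S\theta)=DS,\qquad \partial\kappa=S\theta D-D\theta S,\\
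S\kappa+\theta S\theta S=1=\kappa S+S\theta S\theta .
\end{gathered}\tag{1}$$

Let $\mathcal B$ be the path algebra with vertices $\circ,\bullet$, a loop $D$ at each vertex and an arrow $S$ in each direction, modulo $DS=SD=0$. It is a finite module over $\mathbb C[x,y,z]$, acting through the central elements $x=D_\bullet$, $y=D_\circ$ and $z=S^2$.

**Lemma 2.1.** The cohomology of $\mathrm{End}(F)$ is concentrated in even degree and equals $\mathcal B$.

*Proof.* The closed even maps $F_\circ\to F_\circ$ are the scalars, and the exact ones form the ideal $(x,yz)$. The closed even maps $F_\circ\to F_\bullet$ are the multiples of $S$, and the exact ones form $(x,y)S$. Closed odd maps correspond to syzygies of the coprime pairs $(x,yz)$ and $(x,y)$ respectively. In each case they are the multiples of a single exact map. Exchanging $x$ and $y$ gives the other two cases. ∎

Put

$$R_0=\mathbb C[x,y,z,\ell,\ell'],\qquad W=xyz+\ell\ell' .$$

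Let $J$ be the rank-one factorization of $\ell\ell'$ over $\mathbb C[\ell,\ell']$ whose map from the odd part to the even part is $\ell$. Set $M_v=F_v\otimes J$. Since $H^*\mathrm{End}(J)=\mathbb C$, Lemma 2.1 and the identities (1) also hold for $M_\circ\oplus M_\bullet$.

A *finite complex* over $\mathcal B$ is a bounded complex of finite sums of the two vertex projectives. Replacing these projectives by $M_\circ$ and $M_\bullet$ turns it into a complex in $\mathrm{hmf}(R_0,W)$. We call it *liftable* if it is isomorphic, as a complex in that category, to one whose differential is represented by closed even maps $d'$ with $d'^2=0$ exactly.

A *diagonal automorphism* $\sigma$ of $\mathcal B$ rescales each of the four arrows by a nonzero constant. Applying it to the entries of the differential of $C$ gives a complex $\sigma C$. Grade $\mathcal B$ by $\deg S=1$, $\deg x=2$ and $\deg y=2N-2$.

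**Theorem 2.2.** Let $C$ be a graded liftable finite complex over $\mathcal B$ on which $x$, $y$ and $z$ are null-homotopic. Then $C$ and $\sigma C$ are graded homotopy equivalent for every diagonal automorphism $\sigma$.

We ignore this grading until the end of §4.

## 3. Restrictions on summands

### 3.1. Strings and bands

A *string complex* has generators $g_n$ indexed by an interval of integers. Each generator is a copy of a vertex projective. The generators $g_{n-1}$ and $g_n$ are joined by one arrow of the differential, described by a nonzero integer $m_n$:

- the label is $D^{|m_n|}$ for even $n$, and $S^{|m_n|}$ for odd $n$;
- the arrow points from $g_{n-1}$ to $g_n$ if $m_n>0$, and the other way if $m_n<0$.

Put $s_n=\operatorname{sign}(m_n)$. Reversing the indexing replaces $m_n$ by $-m_{-n}$.

Let $\widetilde Y$ be a two-sided infinite string complex whose letters and vertices have an even period $P$, and suppose that

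$$s_1+\dots+s_P=0.\tag{2}$$

Then $t\colon g_n\mapsto g_{n+P}$ is an automorphism preserving the homological degree. For $\lambda\in\mathbb C^\times$ and $r\ge1$, the finite complex $Y=\widetilde Y/(t-\lambda)^r\widetilde Y$ is called a *band complex*.

We use the following known classification.

> Over the completion of $\mathcal B$ at its arrow ideal, every finite complex is homotopy equivalent to a finite direct sum of shifts of finite string complexes and band complexes.

This is a special case of the classification for complete gentle algebras [BT, Theorems 1.1 and 1.2]; see also [BDF, Theorem 2.7].

**Lemma 3.1.** A finite complex $C$ on which $x,y,z$ are null-homotopic is homotopy equivalent over $\mathcal B$ to a finite sum of band complexes.

*Proof.* First work over the completion. An end generator $g$ of a finite string meets either no $D$-arrow or no $S$-arrow. The $g\to g$ entry of any null-homotopic map then lies in the ideal $(S)$ or $(D)$, respectively. So $x+y$ or $z$ is not null-homotopic on that string. Hence the completion of $C$ is equivalent to the completion of a sum $Y$ of bands.

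Both $C$ and $Y$ become contractible after inverting any one of $x,y,z$. Thus the cohomology modules of all Hom complexes between them are finitely generated over $\mathbb C[x,y,z]$ and supported at the origin. These modules are unchanged by completion, so the equivalence exists over $\mathcal B$. ∎

### 3.2. The obstruction to lifting

The next lemma is our form of the extension obstruction in [KWZ2]. The map $o_Z$ is the product $\mu_4$ of the $A_\infty$-structure used there, which comes from [AAEKO]. We compute what we need directly. Labels along a directed path are listed in the order traversed.

**Lemma 3.2.** Let $Z$ be a finite string complex with labels in $\{D,S,S^2\}$. Define $o_Z\colon Z\to Z[4]$ to have an entry $S^{j-1}$ from the start to the end of every directed path labelled

$$(D,S,D,S^j)\quad\text{or}\quad(S^j,D,S,D),$$

and no other entries. Then $o_Z$ is a chain map. Moreover, $f\circ o_Z\simeq0$ for every chain map $f$ from $Z$ to a liftable complex.

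*Proof.* Regard the differential $d$ of $Z$ as a matrix of maps of factorizations. Define an odd matrix $h$ with entry $S^{j-1}\theta S$ along each path $(D,S^j)$, and $S\theta S^{j-1}$ along each path $(S^j,D)$. By (1), $\partial h=d^2$.

The entries of $dh-hd$ are as follows.

| Path | Entry |
|---|---|
| $(S^i,D,S^j)$ | $S^{j+1}\theta S^{i-1}-S^{j-1}\theta S^{i+1}=0$ |
| $(D,S^2,D)$ | $DS\theta S-S\theta SD=0$ |
| $(D,S,D)$ | $D\theta S-S\theta D=-\partial\kappa$ |

Let $k$ have entry $-\kappa$ along each path $(D,S,D)$, so that $\partial k=dh-hd$. Put $o=h^2-dk-kd$.

Along $(D,S,D,S^j)$, the entry of $o$ is $S^{j-1}(\theta S\theta S+S\kappa)=S^{j-1}$. Along $(S^j,D,S,D)$, it is $(S\theta S\theta+\kappa S)S^{j-1}=S^{j-1}$. Along any other path of length four, it contains the factor $\theta S^2\theta=0$. So $o$ represents $o_Z$. The identity $od-do=\partial(hk-kh)$ shows that $o_Z$ is a chain map.

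Represent the target of $f$ by a complex with $d'^2=0$, and $f$ by closed even maps. Choose an odd $f_1$ with $\partial f_1=d'f-fd$. The map $fh+d'f_1+f_1d$ is closed and odd. By Lemma 2.1 it equals $\partial f_2$ for some even $f_2$. Put

$$c=fk+f_1h-d'f_2+f_2d.$$

Expanding with the Leibniz rule gives

$$\partial c=0,\qquad fo+d'c+cd=\partial(f_1k+f_2h).$$

So $-c$ is a null-homotopy of $f\circ o_Z$. ∎

### 3.3. Unwrapping a band

Give $\mathcal B$ the $\mathbb Z^4$-grading that counts its four arrows separately. Every string complex has a compatible $\mathbb Z^4$-grading. For a band, $t$ is homogeneous of some degree $\omega\in\mathbb Z^4$. If $\omega=0$, the band is itself $\mathbb Z^4$-graded, and rescaling its generators gives $\sigma Y\cong Y$ for every diagonal $\sigma$.

For the rest of this section, **let $Y$ be a band with $\omega\ne0$ that is a summand, up to homotopy, of a complex as in Theorem 2.2.** We will show that no such band exists.

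By (2), both signs occur among the $s_n$. Hence every finite set of generators of $\widetilde Y$ lies in a finite string *subcomplex* $\iota\colon Z\hookrightarrow\widetilde Y$.

**Lemma 3.3.** Let $\phi$ be $x$, $y$ or $z$, or let $\phi=o_Z$ if that map is defined. Then $\iota\phi\simeq0$.

*Proof.* Let $\pi\colon\widetilde Y\to Y$ be the quotient map. We have $\pi\iota\phi\simeq0$, by hypothesis for $x,y,z$ and by Lemma 3.2 for $o_Z$. The exact sequence

$$0\to\widetilde Y\xrightarrow{(t-\lambda)^r}\widetilde Y\to Y\to0$$

gives $[\iota\phi]=(t-\lambda)^r\psi$ for some $\psi\in H^*\mathrm{Hom}(Z,\widetilde Y)$.

This cohomology is $\mathbb Z^4$-graded, and $t$ acts on it invertibly with degree $\omega\ne0$. If $\psi\ne0$, then $(t-\lambda)^r\psi$ is not homogeneous: consider the lowest and highest components with respect to a linear functional positive on $\omega$. But $\phi$ is homogeneous. For $o_Z$ this holds because each entry is obtained from the labels of its path by deleting one copy of each of the four arrows. Hence $[\iota\phi]=0$. ∎

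Call $n$ a *turn* if $n$ is odd and $|m_n|=1$. Put

$$\Sigma_n(k)=\frac1{m_{n+k}}+\frac1{m_{n-k}}.$$

For a real sequence, write $(r_k)\succeq0$ if it vanishes identically or its first nonzero term is positive.

**Proposition 3.4.** The sequence $(m_n)$ satisfies the following conditions.

- **(C0)** $|m_n|=1$ for even $n$, and $|m_n|\le2$ for odd $n$.
- **(C1)** If $n$ is not a turn, then $(s_n\Sigma_n(k))_{k\ge1}\succeq0$.
- **(C2)** Suppose that $n$ is a turn, that $s_{n-1}=s_n=s_{n+1}=s$, and that at least one of $s_{n\pm2}$ equals $s$. Then $\{m_{n-2},m_{n+2}\}=\{2s,-s\}$ and $(-s\Sigma_n(k))_{k\ge3}\succeq0$.

*Proof.* A failure of any condition involves finitely many letters. Take $Z$ large enough to contain the generators concerned, and write $\iota\phi=d\eta+\eta d$. Let $\eta_{i\to j}$ denote the entry of $\eta$ from $g_i$ to $g_j$.

We read this equation modulo $(D)$ or modulo $(S)$, and call the surviving letter $A$. Each generator then meets exactly one arrow. A bracket $[\,\cdot\,]$ equals $1$ if the enclosed condition holds, and $0$ otherwise.

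*Propagation rule.* Let $i<j$ with $j-i$ odd. Suppose that $\phi$ only connects generators whose indices differ by at most $j-i$. If $\eta_{j\to i}$ has nonzero constant term, then

$$\big(1/m_{j+k}+1/m_{i+1-k}\big)_{k\ge1}\succeq0.\tag{3}$$

To see this, put $p=m_{j+1}$ and $q=m_i$. These two arrows carry powers of the same letter $A$. If $p,q>0$, the first term of (3) is positive. If $q<0$, the entry $g_j\to g_{i-1}$ of the equation reads

$$0=A^{|q|}\eta_{j\to i}+[p>0]\,\eta_{j+1\to i-1}A^p,$$

which forces $0<p\le|q|$. If $p<0$, the entry $g_{j+1}\to g_i$ reads

$$0=\eta_{j\to i}A^{|p|}+[q>0]\,A^q\eta_{j+1\to i-1},$$

which forces $0<q\le|p|$. Thus $1/p+1/q\ge0$ in all cases. If equality holds, then $\eta_{j+1\to i-1}$ has nonzero constant term, and we repeat the argument. This proves (3).

Reversing the indexing gives a second version of the rule: if $\eta_{i\to j}$ has nonzero constant term, then the negative of the sequence in (3) is $\succeq0$.

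*Proof of (C0) and (C1).* By reversal we may assume $m_n>0$. Choose $\phi\in\{x,y,z\}$ whose entry at $g_{n-1}$ is $D$ if $n$ is even, and $S^2$ if $n$ is odd. This entry equals $\eta_{n\to n-1}A^{m_n}$, which gives (C0). If $n$ is not a turn, it also shows that $\eta_{n\to n-1}$ has nonzero constant term. Then (3) gives (C1).

*Proof of (C2).* By (C0) we may take $\phi=o_Z$. By reversal we may assume $s=1$.

If $j=m_{n+2}>0$, the entry $g_{n-2}\to g_{n+2}$ reads

$$S^{j-1}=S^j\eta_{n-2\to n+1}+[m_{n-2}<0]\,\eta_{n-3\to n+2}S^{|m_{n-2}|}.$$

If $j=m_{n-2}>0$, the entry $g_{n-3}\to g_{n+1}$ reads

$$S^{j-1}=\eta_{n-2\to n+1}S^j+[m_{n+2}<0]\,S^{|m_{n+2}|}\eta_{n-3\to n+2}.$$

We know that $j\le2$. So in either case $j=2$, the other letter is $-1$, and $\eta_{n-3\to n+2}$ has nonzero constant term. The map $o_Z$ only connects indices differing by $4$, so the second version of the propagation rule applies. It gives $(-\Sigma_n(k))_{k\ge3}\succeq0$. ∎

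## 4. A combinatorial proposition

**Proposition 4.1.** Let $(m_n)$ be a sequence of nonzero integers with even period $P$, satisfying (C0)–(C2). Then $s_1+\dots+s_P\ne0$.

We encode the sequence as a path $u$ among lattice points and pull the path tight, as in the peg-board pictures of [HRW, KWZ2]. Condition (4) below is a form of Markoff's condition on infinite words; compare [Re]. The proof uses no results from these sources.

*Proof.* Write $a''_n=a_{n+1}-2a_n+a_{n-1}$ for second differences. Put $\tau_n=s_n$ if $n$ is a turn, and $\tau_n=0$ otherwise. Define integers $c_n$ and $u_n$ by

$$c_0=0,\qquad c_1=1,\qquad c''_n=2\tau_n,\qquad u_n=c_n+s_n.$$

All first differences of $c$ are odd, and $c''_n=0$ for even $n$. Hence $u_n\equiv n+1\pmod2$ for all $n$, and $c_n\equiv n\pmod4$ for odd $n$.

**Step 1. For every $n$,**

$$(u_{n+k}+u_{n-k}-2u_n+2)_{k\ge1}\succeq0,\qquad (2u_n+2-u_{n+k}-u_{n-k})_{k\ge1}\succeq0.\tag{4}$$

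Negating $m$ and $c$ preserves (C0)–(C2) and the recursion for $c$. So it suffices to prove the first assertion. Fix $n$ and put

$$\Delta_k=u_{n+k}+u_{n-k}-2u_n+2,\qquad G_k=c_{n+k}+c_{n-k}-2u_n+2.$$

Then

$$\Delta_k=G_k+s_{n+k}+s_{n-k},\qquad G_0=2-2s_n,\qquad G_1=G_0+2\tau_n,\qquad G''_k=2(\tau_{n+k}+\tau_{n-k}).$$

We first make an observation.

(∗) *If $G_{j-1}=G_j=0$ and $(\Sigma_n(k))_{k\ge j}\succeq0$, then $(\Delta_k)_{k\ge j}\succeq0$.*

As long as $\Sigma_n(k)=0$, the two letters are opposite, so $\Delta_k=0$ and $G_{k+1}=0$. Consider the first $k$ with $\Sigma_n(k)>0$. If both letters are positive, then $\Delta_k=2$. Otherwise the letters are $1$ and $-2$, at odd positions. Then $\Delta_k=0$, $G_{k+1}=2$ and $G_{k+2}=4$, so $\Delta_{k+1}\ge0$ and $\Delta_{k+2}>0$. This proves (∗).

There are now four cases.

- If $s_n=1$ and $n$ is not a turn, then $G_0=G_1=0$. Apply (C1) and (∗).
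- If $s_n=1$ and $n$ is a turn, then $G_1=2$ and $G_2=4$. So $\Delta_1\ge0$ and $\Delta_2>0$.
- If $s_n=-1$ and $n$ is not a turn, then $G_1=4$. So $\Delta_1>0$.
- If $s_n=-1$ and $n$ is a turn, then $G_1=2$ and $G_2=0$. We are done unless $s_{n-1}=s_{n+1}=-1$ and one of $s_{n\pm2}$ is $-1$. In that case (C2) gives $\{m_{n-2},m_{n+2}\}=\{-2,1\}$. Hence $\Delta_1=\Delta_2=0$ and $G_3=0$. Apply the rest of (C2), and (∗) with $j=3$.

**Step 2. There is an affine function $f$ with $|u_n-f_n|\le1$ for all $n$.**

The sequence $u''$ is $P$-periodic. Among all $P$-periodic sequences $\varepsilon$ with values in $[-1,1]$, choose one minimizing

$$\sum_{n=1}^P\Big(\tfrac12(\varepsilon_{n+1}-\varepsilon_n)^2-\varepsilon_nu''_n\Big).$$

Put $f=u+\varepsilon$. Call $n$ a *lower contact* if $\varepsilon_n=-1$, and an *upper contact* if $\varepsilon_n=1$. The derivative of the sum with respect to $\varepsilon_n$ is $-f''_n$. Thus $f''_n<0$ only at lower contacts, and $f''_n>0$ only at upper contacts.

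At a lower contact $n$, the even integers $\Delta_k$ satisfy

$$\Delta_k=(f_{n+k}+f_{n-k}-2f_n)-\varepsilon_{n+k}-\varepsilon_{n-k}.\tag{5}$$

Suppose that $f''_n<0$. Let $k_1\le\infty$ be the distance from $n$ to the nearest upper contact. For $1\le k\le k_1$,

$$f_{n+k}+f_{n-k}-2f_n=\sum_{|j|<k}(k-|j|)f''_{n+j}\le kf''_n<0.$$

By (5), $\Delta_k<2$ in this range, and hence $\Delta_k\le0$. Moreover, $\Delta_{k_1}<0$ if $k_1$ is finite, and $\Delta_k<0$ for large $k$ otherwise. This contradicts (4).

The second half of (4) excludes $f''_n>0$ in the same way. So $f$ is affine. Its slope is rational, because $f_{n+P}-f_n=u_{n+P}-u_n$ is an integer.

**Step 3. We can arrange $|u_n-f_n|<1$ for all $n$.**

Let $\Lambda=\{(n,w)\in\mathbb Z^2: w\equiv n \bmod 2\}$. The points $(n,u_n\pm1)$ are consecutive points of $\Lambda$ on a vertical line. So the contacts are exactly those $n$ with $(n,f_n)\in\Lambda$. If there are any, they form an arithmetic progression, say of step $\nu$.

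Suppose that both types of contact occur. Among the maximal runs of consecutive contacts of one type, choose a shortest one, of length $r$. By symmetry, assume that it consists of lower contacts. Let $n$ be its last element. Then $n+\nu,\dots,n+r\nu$ and $n-r\nu$ are upper contacts. By (5), $\Delta_k\le0$ for $1\le k\le r\nu$, and $\Delta_{r\nu}=-2$. This contradicts (4).

So at most one type of contact occurs. Adding a small constant to $f$ removes all contacts.

**Step 4. Counting signs.**

The graph of $f$ now lies strictly between two adjacent parallel lines that meet $\Lambda$. These lines are consecutive integer level sets of a linear function mapping $\Lambda$ onto $\mathbb Z$. That function has constant parity on the coset

$$\Lambda_*=(1,3)+2\Lambda=\{(n,w): n\text{ odd},\ w\equiv n+2 \bmod 4\}.$$

Hence one of the two lines misses $\Lambda_*$. Write it as the graph of $\bar f$.

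We have $|u_n-\bar f_n|\le1$, with equality exactly on the nonempty set $I=\{n:(n,\bar f_n)\in\Lambda\}$. On $I$, the difference $u_n-\bar f_n$ is a constant $\pm1$. Both $u-\bar f$ and $c-\bar f$ are $P$-periodic.

Choose $n_0\in I$. The point reflection in $(n_0,\bar f_{n_0})$ preserves the line and every coset of $2\Lambda$ in $\Lambda$.

For odd $n$ we have $|c_n-\bar f_n|\le2$. Equality is impossible, because the line misses $\Lambda_*$. So $c_n$ is the unique integer congruent to $n$ modulo $4$ at distance less than $2$ from $\bar f_n$. It follows that $c-\bar f$ changes sign under $n\mapsto2n_0-n$ at odd positions. The same holds at even positions, where its value is the average of the two neighbouring values. Therefore $c-\bar f$ sums to zero over a period.

For $n\notin I$, the number $u_n$ is the unique integer congruent to $n+1$ modulo $2$ at distance less than $1$ from $\bar f_n$. So $u-\bar f$ also changes sign under the reflection, away from $I$. We conclude that

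$$\sum_{n=1}^P s_n=\sum_{n=1}^P(u_n-\bar f_n)-\sum_{n=1}^P(c_n-\bar f_n)=\pm\#\big(I\cap[1,P]\big)\ne0.\qquad∎$$

**Proof of Theorem 2.2.** Propositions 3.4 and 4.1 contradict (2). So every band summand of $C$ has $\omega=0$.

The homotopy category of graded finite complexes is Krull–Schmidt, since $\mathcal B$ is nonnegatively graded with finite-dimensional pieces and semisimple degree-zero part. Let $C'$ be a nonzero indecomposable graded summand of $C$. By Lemma 3.1, after forgetting the grading it is a sum of bands. These all have $\omega=0$. Hence there are inverse ungraded equivalences $\varphi\colon C'\to\sigma C'$ and $\psi\colon\sigma C'\to C'$.

Decompose these maps by degree. Then $\sum_j\psi_{-j}\varphi_j\simeq1$. The degree-zero endomorphism ring of $C'$ is local, so some $\psi_{-j}\varphi_j$ is invertible. Since $\sigma C'$ is indecomposable, $\varphi_j$ is an equivalence.

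The homology of $C'$ is nonzero. It is finite-dimensional because $x,y,z$ annihilate it, and it has the same graded dimension as the homology of $\sigma C'$. Therefore $j=0$. ∎

## 5. The complex of a four-ended tangle

### 5.1. Equivariant sl(N) complexes

We use the Khovanov–Rozansky construction over $\mathbb C[a,b]$ with potential

$$p(X)=\frac{X^{N+1}}{N+1}+aX^2+bX,\qquad \deg X=2,\quad\deg a=2N-2,\quad\deg b=2N.$$

For $N\ge3$ this is a specialization of Krasner's equivariant theory [Kr]. For $N=2$ it is obtained from that theory by adjoining $a$ and translating $X$. We recall the facts we need from [KR1, §§6–8] and [Kr, §§2–4].

**(F1) Local pieces.** Marks on a diagram carry variables. An arc from mark $j$ to mark $i$ carries the Koszul factorization of $p(x_i)-p(x_j)$ on the ideal $(x_i-x_j)$.

Label four upward-oriented ends $x_1,x_2,x_3,x_4$, clockwise from the top left. The two parallel arcs $\Gamma_\circ$ and the wide edge $\Gamma_\bullet$ carry the Koszul factorizations of

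$$W=p(x_1)+p(x_2)-p(x_3)-p(x_4)$$

on the respective ideals

$$(x_1-x_4,\ x_2-x_3),\qquad (x_1+x_2-x_3-x_4,\ x_1x_2-x_3x_4).$$

Up to isomorphism and a fixed degree shift, each such factorization depends only on its potential and its ideal.

A crossing carries a two-term complex on one of two closed even maps $\chi_0,\chi_1$ of degree one between $C(\Gamma_\circ)$ and $C(\Gamma_\bullet)$. Both composites of these maps are homotopic to $\pm(x_1-x_3)$. The complex $C(T)$ of a diagram is the tensor product of its local pieces. In particular, its homological differential squares to zero exactly.

**(F2) Decompositions.** Let $E_i$ be the wide edge between strands $i$ and $i+1$, and let $\langle1\rangle$ denote the parity shift. The following hold in the graded homotopy category of factorizations, with degree shifts suppressed.

- A circle is a sum of $N$ copies of the empty graph, shifted by $\langle1\rangle$.
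- A wide edge with its right strand closed is a sum of $N-1$ arcs, shifted by $\langle1\rangle$.
- $E_iE_i\cong E_i\oplus E_i$.
- $E_iE_{i+1}E_i\oplus E_{i+1}\cong E_{i+1}E_iE_{i+1}\oplus E_i$.

**(F3) Closed diagrams.** For a link diagram, taking the cohomology of each factorization gives a complex $\mathcal C$ of finitely generated graded free $\mathbb C[a,b]$-modules. The mark variables act on it, and $p'(x_i)$ acts as zero. The quotient $\mathcal C/(a,b)$ is the sl(N) complex. Up to a fixed shift, $\overline C_N=\mathcal C/(a,b,x_i)$ is the complex reduced at the mark $i$.

### 5.2. Coordinates

Let $R=\mathbb C[a,b,x_1,x_2,x_3,x_4]$. Introduce coordinates by

$$\begin{aligned}x_1&=e+\ell+x+z,&\qquad x_2&=e+\ell-x-z,\\ x_3&=e-\ell+x-z,&x_4&=e-\ell-x+z.\end{aligned}$$

The polynomial $W|_{\ell=0}$ is odd in $x$ and odd in $z$. It therefore equals $xyz$, where

$$y=8a+y_0(e,x^2,z^2)\tag{6}$$

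and $y_0$ is homogeneous of degree $2N-2$. Thus $W=xyz+\ell\ell'$, where $\ell'-4b$ does not involve $b$. It follows that $R=R_0[e]$, with $R_0$ and $W$ as in §2.

The two ideals in (F1) are $(\ell,x)$ and $(\ell,xz)$. Hence $C(\Gamma_v)\cong M_v\otimes\mathbb C[e]$ for $v=\circ,\bullet$. By Lemma 2.1, the endomorphism algebra of their sum is $\mathcal B[e]$. Its grading is that of §2, with $\deg e=2$.

### 5.3. Braid form

The three mutations are the nontrivial elements of a normal subgroup of the mapping class group of the four-punctured sphere [FM, §2.2]. So we may parametrize the ball so that all four ends of the inner tangle point upward.

By Alexander's theorem for tangles [J, Lemma 3.4], the tangle then has a diagram $T$ obtained from an $n$-strand braid by closing strands $3,\dots,n$ on the right. Fix such a diagram. The next argument is standard; compare [J, Ra].

**Lemma 5.1.** After one overall parity shift, every term of $C(T)$ is isomorphic to a finite sum of degree shifts of $C(\Gamma_\circ)$ and $C(\Gamma_\bullet)$. Thus $C(T)$ is a graded finite complex over $\mathcal B[e]$.

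*Proof.* We claim that every word in $E_1,\dots,E_{n-1}$ is a summand of a sum of words containing $E_{n-1}$ at most once. Induct on $n$, and then on the number of occurrences of $E_{n-1}$.

By induction on $n$, we may assume that the subword between two consecutive occurrences contains $E_{n-2}$ at most once. Commuting distant letters produces $E_{n-1}E_{n-1}$ or $E_{n-1}E_{n-2}E_{n-1}$. The last two relations in (F2) then lower the number of occurrences. This proves the claim.

Now close the last strand. The first two relations in (F2) turn each such word into a sum of words on $n-1$ strands, with exactly one parity shift. Repeat until two strands remain. Every resolution of $T$ is then a summand of a sum of degree shifts of the $C(\Gamma_v)\langle n-2\rangle$. Finally, every finitely generated graded projective $\mathcal B[e]$-module is a sum of shifts of the two vertex projectives. ∎

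### 5.4. The effect of mutation

**Lemma 5.2.** For each of the three mutations $\rho$, there is a diagonal automorphism $\sigma$ of $\mathcal B$, extended by $\sigma(e)=e$, such that $C(\rho T)\cong\sigma C(T)$.

*Proof.* Let $\rho_1$ be rotation about the vertical axis. Let $\rho_2$ be rotation about the horizontal axis, followed by reversal of all strands. The third mutation is their composite. On diagrams, each $\rho_i$ reflects the underlying planar graph and preserves the sign of every crossing. The boundary variables are permuted by

$$\mu_1=(12)(34)\colon (x,z)\mapsto(-x,-z),\qquad \mu_2=(14)(23)\colon(\ell,x)\mapsto(-\ell,-x).$$

Both permutations fix $e$, and both fix $y$ by (6). We have $\mu_1W=W$ and $\mu_2W=-W$.

Let $\Phi_1$ rename variables by $\mu_1$. Let $\Phi_2$ rename them by $\mu_2$ and multiply $\delta$ by $\sqrt{-1}$. These are graded autoequivalences of $\mathrm{hmf}(R,W)$. The $\mu_i$ preserve the ideals $(\ell,x)$ and $(\ell,xz)$, so the $\Phi_i$ fix each $C(\Gamma_v)$ up to isomorphism.

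Each $\Phi_i$ therefore induces a graded automorphism of $\mathcal B[e]$. It fixes the idempotents and $e$, and multiplies $x$ and $y$ by signs. It rescales each arrow $S$, because the corresponding space of degree-one morphisms is one-dimensional. So it is diagonal.

It remains to check that $C(\rho_iT)\cong\Phi_iC(T)$. Renaming variables and multiplying $\delta$ by $\sqrt{-1}$ both commute with tensor products, so this is a local question. For arcs it follows from (F1). For a crossing, the previous paragraph shows that both terms are preserved and that the map $\chi_j$ is multiplied by a nonzero scalar. The resulting two-term complex is isomorphic to the original. This local argument applies to any diagram, so it also covers the composite mutation. ∎

**Proposition 5.3.** As graded complexes in $\mathrm{hmf}(R,W)$,

$$C(T)\otimes\mathrm{Kos}(e,x,y,z)\ \simeq\ C(\rho T)\otimes\mathrm{Kos}(e,x,y,z).$$

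*Proof.* Let $X$ be $C(T)$, regarded as a complex over $\mathcal B[e]$. Put

$$C=(X/eX)\otimes\mathrm{Kos}(x,y,z).$$

The elements $x,y,z$ are null-homotopic on $C$. Reducing factorizations modulo $e$ induces the quotient map $\mathcal B[e]\to\mathcal B$. So $C$ is represented by the complex of factorizations $(C(T)/e)\otimes\mathrm{Kos}(x,y,z)$, whose differential squares to zero exactly. Hence $C$ is liftable, and Theorem 2.2 gives $C\simeq\sigma C$.

Regard $C$ and $\sigma C$ as complexes of $\mathcal B[e]$-modules on which $e$ acts as zero. Then $X\otimes\mathrm{Kos}(e,x,y,z)$ and $\sigma X\otimes\mathrm{Kos}(e,x,y,z)$ are bounded graded projective resolutions of them. They are therefore homotopy equivalent. Now apply Lemma 5.2. ∎

## 6. Proofs of the main theorems

**Proof of Theorem B.** Tensor the equivalence of Proposition 5.3 over $R$ with the complex of the outer tangle, and take the cohomology of each factorization. This gives a graded equivalence

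$$\mathcal C(L)\otimes\mathrm{Kos}(e,x,y,z)\simeq\mathcal C(L')\otimes\mathrm{Kos}(e,x,y,z).\tag{7}$$

We identify the homology of each side.

By (6), $\mathrm{Kos}(e,x,y,z)\cong\mathrm{Kos}(a,e,x,z)$. The element $\ell$ is null-homotopic on both $C(\Gamma_v)$, so it acts as zero on $\mathcal C(L)$ by Lemma 5.1. Modulo $\ell$, the triples $(e,x,z)$ and $(x_1,x_2,x_3)$ differ by an invertible linear change. So the left side of (7) is isomorphic to

$$\mathcal C(L)\otimes\mathrm{Kos}(a,x_1,x_2,x_3).$$

Each term of $\mathcal C(L)$ is a finitely generated graded module over

$$\mathbb C[a,b,x_1]/(x_1^N+2ax_1+b)\cong\mathbb C[a,x_1].$$

By (F3) it is free over $\mathbb C[a,b]$, so it has depth two. The Auslander–Buchsbaum formula shows that it is free over $\mathbb C[a,x_1]$. Also, $b$ lies in the ideal $(a,x_1)$ of this ring. Hence the left side of (7) is quasi-isomorphic to

$$\overline C_N(L)\otimes\mathrm{Kos}(x_2,x_3),$$

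where the reduction is at $x_1$. The same reasoning applies to $L'$.

Variables on the same link component act homotopically, by homotopies commuting with all the mark variables. Indeed, at a crossing with differential $\chi_j$, the map $\chi_{1-j}$ is such a homotopy up to sign, by (F1). Let $V$ be the two-dimensional bigraded space underlying $\mathrm{Kos}(0)$, where $0$ is given degree two.

If the sphere meets one component, then $x_2$ and $x_3$ are null-homotopic on $\overline C_N$. So (7) gives

$$\overline H_N(L)\otimes V^{\otimes2}\cong\overline H_N(L')\otimes V^{\otimes2}.$$

If it meets two components, then the outgoing ends $x_1$ and $x_2$ lie on different components, and $x_3$ is homotopic to one of them. So (7) gives an isomorphism of the doubly reduced homologies, each tensored with $V$.

All these spaces are finite-dimensional. Cancelling the Poincaré polynomial of $V^{\otimes2}$ or of $V$ proves both parts. ∎

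**Proof of Theorem A.** Rasmussen proved [Ra, Theorem 1] that, for a knot $K$ and all sufficiently large $N$,

$$\overline H_N^{I,J}(K)\cong\bigoplus_{i+Nj=I,\ (k-j)/2=J}\overline H^{i,j,k}(K).$$

The spaces $\overline H(K)$ and $\overline H(K')$ are finite-dimensional. For large $N$, the map $(i,j,k)\mapsto(i+Nj,(k-j)/2)$ is therefore injective on the union of their supports. Theorem B now gives $\overline H^{i,j,k}(K)\cong\overline H^{i,j,k}(K')$ for all $i,j,k$.

Unreduced HOMFLY-PT homology is the tensor product of $\overline H$ with the unreduced homology of the unknot [Ra, §2]. It is therefore invariant as well. ∎
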